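\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\OO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bV}{\mathbf V}
\newcommand{\bW}{\mathbf W}
\newcommand{\bM}{\mathbf M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\PP}{\mathbb P}
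\newcommand{\eps}{\varepsilon}
\newcommand{\Kb}{\overline K}
\newcommand{\Ea}{E^{a}}
\DeclareMathOperator{\charact}{char}
\DeclareMathOperator{\Spec}{Spec}

\title{Springer's theorem for function fields in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11E81, 11E04, 12J25, 14G22}

\begin{document}

\begin{abstract}
Let $K$ be a field of characteristic $0$, complete for a valuation of rank one. We bound the $u$-invariant of function fields in any number $t$ of variables over $K$, in every residue characteristic. For non-dyadic $K$ we obtain the exact value predicted by Springer's theorem whenever that value is at least $2^{t+3}$. For a dyadic discrete valuation with imperfect residue field $\Kb$ we obtain the optimal bound $2^{t+2}[\Kb:\Kb^2]$, which Parimala and Suresh conjectured for $t=1$. Both results follow from a local--global principle for isotropy.
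\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

By a theorem of Springer \cite{Sp}, a quadratic form over a complete discretely valued field $K$ with residue field $\Kb$ of characteristic different from $2$ is anisotropic exactly when its two residue forms are. Hence $u(K)=2u(\Kb)$, where $u$ denotes the supremum of the dimensions of anisotropic forms. Over a dyadic field, totally singular residue forms appear. Elomary and Tignol \cite{ET} describe the tame part of the Witt group. Verstraete \cite{V}, extending work of Arason, filters the remaining part, with quotients such as $\Kb\otimes_{\Kb^2}\Kb$. The size of anisotropic forms is then governed by $[\Kb:\Kb^2]$; see also \cite{MMW}.

One expects the residue field to control the function fields over $K$ in the same way. In one variable and in the non-dyadic case, this is a theorem of Harbater, Hartmann and Krashen \cite{HHK}, extended to arbitrary value groups by Becher, Daans and Mehmeti \cite{BDM}. The corresponding local--global principles are in \cite{CTPS,Me}. For function fields $F$ in one variable over a dyadic discretely valued field, Parimala and Suresh conjectured that $u(F)\le 8[\Kb:\Kb^2]$. They proved this for perfect $\Kb$ \cite{PS1}, and gave a larger bound in general \cite{PS2}. In several variables, the known exact values concern special residue fields. The main one is Leep's theorem for $p$-adic fields \cite{Le}, which rests on Heath-Brown's point counts over finite fields \cite{HB}. The purpose of this paper is to treat any number of variables and general residue fields.

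To state the results, let $K$ be a field of characteristic $0$, complete for a valuation $v$ of rank one, with value group $\Gamma_K$. For any field $k$, let $u_t(k)$ be the supremum of $u(F)$ over the finitely generated extensions $F/k$ of transcendence degree $t$. Put
\[
\beta_t(K)=\begin{cases}
|\Gamma_K/2\Gamma_K|\,u_t(\Kb)&\text{if }\charact\Kb\ne2,\\
2^{t+1}\iota(K)&\text{if }\charact\Kb=2,
\end{cases}
\qquad \mu_t(K)=\max\{\beta_t(K),2^{t+3}\}.
\]
The number $\iota(K)$ is introduced in Definition~\ref{def:iota}. It is at most $2[\Kb:\Kb^2]$ when $v$ is discrete.

\medskip
1) (Main result) \emph{For every $t\ge0$ we have $u_t(K)\le\mu_t(K)$. In particular:}
\begin{itemize}
\item \emph{if $\charact\Kb\neq2$ and $|\Gamma_K/2\Gamma_K|\,u_t(\Kb)\ge2^{t+3}$, then}
\begin{equation}\label{eq:nondyadic}
u_t(K)=|\Gamma_K/2\Gamma_K|\,u_t(\Kb);
\end{equation}
\item \emph{if $v$ is discrete and $\Kb$ is imperfect of characteristic $2$, then}
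\begin{equation}\label{eq:dyadic}
u_t(K)\le 2^{t+2}[\Kb:\Kb^2].
\end{equation}
\end{itemize}

\medskip
2) \emph{Suppose that $\Gamma_K$ is countable, and let $F/K$ be finitely generated of transcendence degree $t\geq1$. Let $q$ be a quadratic form over $F$ with $\dim q>\frac12\mu_t(K)+2^{t+2}$. If $q$ is isotropic over the completion of $F$ at every rank one valuation that extends $v$ or is trivial on $K$, then $q$ is isotropic.}

\medskip
The term $2^{t+3}$ is a limitation of the method. When $t\ge2$ and $\beta_t(K)<2^{t+3}$, we do not prove that $u_t(K)\le\beta_t(K)$. For a dyadic discrete valuation with perfect residue field, for instance, we get $2^{t+3}$ where $2^{t+2}$ is expected.

\begin{example}
Suppose that $v$ is discrete and non-dyadic, and that some finite extension of $\Kb$ carries an anisotropic form of dimension $4$. Then $u_t(K)=2u_t(\Kb)$ for all $t$.
\end{example}

\begin{example}\label{ex:sharp}
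Let $v$ be discrete with uniformizer $\pi$, and let $\Kb=\mathbb F_2(s_1,\dots,s_d)$ with $d\ge1$. Lift the $s_i$ to $K$. The tensor product of $x^2+xy+y^2$ with $\langle1,s_1\rangle,\dots,\langle1,s_d\rangle$ and $\langle1,\pi\rangle$ is anisotropic of dimension $2^{d+2}$. Therefore $u(K(x_1,\dots,x_t))=2^{t+d+2}$, and \eqref{eq:dyadic} is an equality.
\end{example}

The proof is by induction on $t$. We view $F$ as a function field in $t-1$ variables over the function field $E$ of a curve. The form is isotropic locally on that curve, and the local solutions must be glued. They lie in a space of infinite dimension over $E$, so the main step is to find a finite-dimensional space of solutions in which gluing is possible.

Section~\ref{s:complete} contains the bounds for complete fields. Section~\ref{s:patch} glues $R$-equivalent local points of a rationally connected variety. In Section~\ref{s:almost} we construct a large bundle that is nearly isotropic along a given divisor. It is used in Section~\ref{s:variety} to build the required space of solutions. The results above are proved in Section~\ref{s:main}; see Theorems~\ref{th:lg} and~\ref{th:main} and Corollary~\ref{cor:main}.

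\section{Complete fields}\label{s:complete}

In this section, $K$ is as above and $|\cdot|$ is its absolute value. The polar form of a quadratic form $q$ is written $b(x,y)=q(x+y)-q(x)-q(y)$. Norms are ultrametric. For each $\kappa>1$, a finite-dimensional normed $K$-space has a \emph{$\kappa$-orthogonal} basis, that is, a basis with $\max\|c_ie_i\|\le\kappa\|\sum c_ie_i\|$ for all $c_i\in K$ \cite[\S2.6]{BGR}.

\subsection{The dyadic case}
Suppose $|2|<1$. Value groups and residue fields do not detect defect, so we work with the following substitute for the degree of imperfection.

\begin{definition}\label{def:iota}
Let $\iota(K)$ be the least integer $\iota$ with the following property, or $\infty$ if there is none. For every real $\theta>|2|$, every finite-dimensional normed $K$-space $W$ and all nonzero $a_1,\dots,a_N\in W$ with $N>\iota\dim W$, there are $c_i\in K$, not all zero, such that
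\[
\Bigl\|\sum c_i^2a_i\Bigr\|\le\theta\max\|c_i^2a_i\|.
\]
\end{definition}

\begin{lemma}\label{l:iota}
\begin{enumerate}
\item If $v$ is discrete, then $\iota(K)\le2[\Kb:\Kb^2]$.
\item Let $L$ be the completion of $K(z)$ at a rank one valuation extending $v$. Then $\iota(L)\le\iota(K)$ if $z$ is algebraic over $K$, and $\iota(L)\le2\iota(K)$ otherwise.
\item $u(K)\le2\iota(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the $\tau_j$ be lifts of a basis of $\Kb$ over $\Kb^2$, together with their products by a uniformizer. Removing leading terms finitely many times, we write any $a\in K$ as $\sum\tau_j\lambda_j^2+a'$ with $|\tau_j\lambda_j^2|\le|a|$ and $|a'|\le|2a|$. Do this for the $l$-th coordinate of $a_i$ in a $\kappa$-orthogonal basis of $W$, obtaining elements $\lambda_{ilj}$. If $N>2[\Kb:\Kb^2]\dim W$, the linear equations $\sum_ic_i\lambda_{ilj}=0$ have a nontrivial solution. It satisfies $\|\sum c_i^2a_i\|\le\kappa|2|\max\|c_i^2a_i\|$.

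(2) We adapt the Lang--Nagata count \cite{La}. Let $W$ be a normed $L$-space of dimension $m$. In the algebraic case, let $N>\iota(K)m$ and let $(e_j)$ be a $\kappa$-orthogonal $K$-basis of $L$. In the transcendental case, let $N>2\iota(K)m$. After a small perturbation and a common scaling, the coordinates of the $a_i$ are polynomials in $z$ of degree at most $h_0$. Let $(e_j)$ be a $\kappa$-orthogonal basis of the polynomials of degree less than $h$, with $h$ large. The $Nh$ vectors $e_j^2a_i$ lie in a $K$-space of dimension at most $m(2h+h_0)$.

In both cases, Definition~\ref{def:iota} applies over $K$ to the $e_j^2a_i$ and gives scalars $c_{ij}$. Put $c_i=\sum_jc_{ij}e_j$. The cross terms in $c_i^2$ are divisible by $2$, so $\|\sum c_i^2a_i\|\le\theta\kappa^2\max\|c_i^2a_i\|$. Since $\theta>|2|$ and $\kappa>1$ are arbitrary, the claim follows.

(3) Let $q$ be anisotropic of dimension $n$. By Hensel's lemma, $\|x\|=|q(x)|^{1/2}$ satisfies $|b(x,y)|\le\|x\|\|y\|$, so it is a norm. Take a $\kappa$-orthogonal basis $(e_i)$, and let $b'$ be the alternating form with $b'(e_i,e_j)=b(e_i,e_j)$ for $i<j$. Then $|(b-b')(x,y)|\le|2|\kappa^2\|x\|\|y\|$. Let $f_1,\dots,f_N$ be a $\kappa$-orthogonal basis of a totally isotropic subspace for $b'$, with $N\ge n/2$. If $N>\iota(K)$, apply the definition to the scalars $q(f_i)$. For $x=\sum c_if_i\neq0$ we get
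\[
\|x\|^2=|q(x)|\le\max\{\theta,|2|\kappa^2\}\,\kappa^2\|x\|^2.
\]
This is absurd when $\theta$ is close to $|2|$ and $\kappa$ is close to $1$.
\end{proof}

\subsection{Extensions}
In characteristic different from $2$ we have $u(k(x))\ge2u(k)$. Hence $\beta_{t+1}\ge2\beta_t$ and $\mu_{t+1}\ge2\mu_t$ in all cases.

\begin{proposition}\label{p:beta}
Let $L$ be the completion of a finitely generated extension of $K$ of transcendence degree $j$, at a rank one valuation extending $v$. Then $u(L)\le\beta_0(L)$, and $\beta_t(L)\le\beta_{t+j}(K)$ for all $t$.
\end{proposition}

\begin{proof}
In the dyadic case, apply Lemma~\ref{l:iota} to one generator at a time. In the non-dyadic case, Springer's theorem for Henselian fields gives $u(L)=|\Gamma_L/2\Gamma_L|\,u(\overline L)$; see \cite[\S3]{BDM}. Let $\rho$ be the rational rank of $\Gamma_L/\Gamma_K$ and let $\delta$ be the transcendence degree of $\overline L/\Kb$. Then $\rho+\delta\le j$ by Abhyankar's inequality, $u_t(\overline L)\le u_{t+\delta}(\Kb)$, and $|\Gamma_L/2\Gamma_L|\le2^\rho|\Gamma_K/2\Gamma_K|$ by \cite[Proposition 2.1]{BDM}.
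\end{proof}

\section{Patching along a curve}\label{s:patch}

In this section, $\Gamma_K$ is countable, $E$ is a function field in one variable over $K$, and $C$ is the Berkovich analytification of its smooth projective curve. We write $\mathfrak M(W)$ for the field of meromorphic functions on a connected domain $W\subset C$. Thus $\mathfrak M(C)=E$.

By \cite[\S2]{Me}, every open cover of $C$ is refined by a \emph{nice cover}. This is a finite cover by connected affinoid domains $U_i$, none contained in another, whose boundaries consist of points of type $3$. Two members meet only at common boundary points, and no point lies in three members. A point $\eta$ of type $3$ has two branches, and $\{\eta\}$ is an affinoid domain whose algebra is the completed residue field $\mathcal H(\eta)$. The algebraic closure $\Omega_\eta$ of $E$ in the local ring at $\eta$ is a Henselian field with completion $\mathcal H(\eta)$. A finite union of affinoid domains is either affinoid or all of $C$.

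Recall that $R$-equivalence on the rational points of a proper variety is generated by the relation of lying on a common image of $\PP^1$, defined over the base field. We use the following theorem of Koll\'ar \cite[Theorem 23]{Ko}. Let $Y$ be smooth, projective and rationally connected, of dimension at least $3$, over a large field of characteristic $0$, for example a Henselian one. Then two distinct $R$-equivalent points are joined by a map $g\colon\PP^1\to Y$ with $g^*T_Y$ ample. In the next proposition, such curves take the place of the rational groups used in \cite{HHK,Me}.

\begin{proposition}\label{p:patch}
Let $Y$ be a smooth projective rationally connected $E$-variety and let $(U_i)$ be a nice cover. For each $i$, let $W_i$ be a connected affinoid neighbourhood of $U_i$, let $E_i\subset\mathfrak M(W_i)$ be finite over $E$, and let $y_i\in Y(E_i)$. Suppose that $y_i$ and $y_j$ are $R$-equivalent over $\Omega_\eta$ whenever $\eta\in U_i\cap U_j$ and $i\ne j$. Then $Y(E)\ne\emptyset$.
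\end{proposition}

\begin{proof}
Replacing $Y$ by $Y\times\PP^3$, we may assume that $d=\dim Y\ge3$ and that the $y_i$ are distinct.

A neighbourhood of $y_i$ is defined in some $\mathbb A^d\times\mathbb A^l$ by equations $x=H(a,x)$. Here $y_i$ is the origin, and $H$ has no constant term and no term linear in $x$ alone. Let $\delta\in\OO(W_i)$ be a common denominator of the coefficients. After substituting $(\delta^2a,\delta x)$ for $(a,x)$ and dividing by $\delta$, the equations have the same shape and have coefficients in $\OO(W_i)$. They can be solved for $x$ by power series in $a$, convergent on a small polydisc. For each connected affinoid $W\subset W_i$ and each small $a\in\OO(W)^d$, we obtain a point $\phi_i(a)\in Y(\mathfrak M(W))$. Where $\delta$ is invertible, $\phi_i$ is an analytic chart around $y_i$.

Let $\eta\in U_i\cap U_j$. Choose $g$ over $\Omega_\eta$ as in Koll\'ar's theorem, with $g(0)=y_i$ and $g(\infty)=y_j$. Since $H^1(g^*T_Y(-2))=0$, evaluation at $(0,\infty)$ is a map $\operatorname{Hom}(\PP^1,Y)\to Y\times Y$ that is smooth at $g$. A local section gives an analytic family $\Theta_\eta(a,a',\lambda)$ of points of $Y$ over a neighbourhood $A_\eta$ of $\eta$. It is defined for small $a,a'$ and for all $\lambda\in\PP^1$, and
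\begin{align*}
\Theta_\eta(a,a',\lambda)&=\phi_i\bigl(a+\lambda G(a,a',\lambda)\bigr)&&\text{for small }\lambda,\\
\Theta_\eta(a,a',\lambda)&=\phi_j\bigl(a'+\lambda^{-1}G'(a,a',\lambda^{-1})\bigr)&&\text{for large }\lambda,
\end{align*}
where $G,G'$ are convergent power series over $\OO(A_\eta)$. We take the $A_\eta\subset W_i\cap W_j$ to be small, disjoint, connected affinoids, each with two boundary points $\eta_i\in U_i$ and $\eta_j\in U_j$ of type $3$. Let $U_i'$ be the closure of $U_i\setminus\bigcup A_\eta$.

Given $\epsilon>0$, weak approximation provides $\lambda_\eta\in E$ with $|\lambda_\eta(\eta_i)|<\epsilon$ and $|\lambda_\eta(\eta_j)|>1/\epsilon$. We look for small $a_i\in\OO(U_i')^d$ and $a_{\eta i},a_{\eta j}\in\OO(A_\eta)^d$ such that
\begin{align*}
a_i-a_{\eta i}&=\lambda_\eta G(a_{\eta i},a_{\eta j},\lambda_\eta)&&\text{in }\mathcal H(\eta_i)^d,\\
a_j-a_{\eta j}&=\lambda_\eta^{-1}G'(a_{\eta i},a_{\eta j},\lambda_\eta^{-1})&&\text{in }\mathcal H(\eta_j)^d.
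\end{align*}
The left sides form a bounded linear map of Banach spaces that does not depend on $\epsilon$. It is surjective, by Tate's acyclicity theorem on each affinoid $U_i'\cup\bigcup_{\eta\in U_i}A_\eta$. On a fixed small ball, the right sides have norm and Lipschitz constant $O(\epsilon)$. For small $\epsilon$, the open mapping theorem and successive approximation give a solution.

The points $\phi_i(a_i)$ on $U_i'$ and $\Theta_\eta(a_{\eta i},a_{\eta j},\lambda_\eta)$ on $A_\eta$ now agree on the overlaps. The ratios of their homogeneous coordinates glue to elements of $\mathfrak M(C)=E$.
\end{proof}

\section{Nearly isotropic bundles}\label{s:almost}

In this section and the next, $E$ is any field of characteristic $0$, with algebraic closure $\Ea$. The extension $F/E$ is finitely generated and regular, of transcendence degree $e\ge1$. We fix a nonsingular quadratic space $(V,q)$ of dimension $n$ over $F$ and a normal projective model $X_0$ of $F/E$. We also fix a locally free sheaf $\cV\subset V$ of rank $n$ on $X_0$ with $q(\cV)\subset\OO$. Its dual with respect to $b$ is denoted by $\cV^\sharp\subset V$. Pull-backs of bundles and divisors keep their names.

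\begin{definition}
We say that $\cV$ has \emph{index at least $(\rho_1,\rho_2)$} if, at every point $\xi\in X_0$ of codimension $1$ (resp.\ at least $2$), the module $\cV^\sharp\otimes\widehat\OO_\xi$ has a totally isotropic direct summand of rank $\rho_1$ (resp.\ $\rho_2$).
\end{definition}

Let $D$ be an ample effective Cartier divisor with $\cV^\sharp\subset\cV(D)$, and put $U=X_0\setminus D$. Then $q(\cV^\sharp)\subset\OO(D)$, and $\cV^\sharp=\cV$ on $U$. A \emph{modification} $X\to X_0$ is a sequence of normalized blow-ups with centres over $D$. A subbundle over $U_{\Ea}$ of a given bundle extends to a subbundle on a suitable modification. To see this, blow up the ideal of its Pl\"ucker coordinates and the conjugates of that ideal.

We often use the following form of Bertini's theorem. On a variety of dimension $\delta$, a general section of a globally generated bundle of matrices avoids every rank locus of codimension greater than $\delta$. For $p\le p'$, the $p\times p'$ matrices of rank less than $p$ have codimension $p'-p+1$.

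\begin{proposition}\label{p:almost}
Let $r\ge e$ and $r'=r+e-1$. Suppose that $n\ge r'+e$ and that $\cV$ has index at least $(r,r+r')$. Fix finitely many subbundles $\mathcal P$ of $\cV$ over $U_{\Ea}$ whose ranks differ from $r'$ by at least $e$. Then there are a modification $X$, a bundle $\cM$ of rank $r'$ on $X$ and a map $\varphi\colon\cM\to\cV^\sharp$ such that:
\begin{enumerate}
\item $\varphi$ has rank at least $r$ at every point, and rank $r'$ on $U$;
\item each pairing $b(\varphi(\cdot),\cdot)$ on $\cM\times\mathcal P$ has maximal rank everywhere on $U_{\Ea}$;
\item $q(\varphi(\cM))\subset\OO(-2D)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w$ range over the divisorial valuations of $F/E$. For a map $\psi$ from a bundle to $\cV^\sharp$ on some modification, put $d_w(\psi)=w(\mathfrak q)+w(D)\ge0$, where $\mathfrak q$ is the fractional ideal generated by the values of $q\circ\psi$. Condition (3) says that $d_w(\varphi)\ge3w(D)$ for all $w$. We begin with two constructions.

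\emph{General position.} Suppose that $\psi\colon\cN\to\cV^\sharp$ has rank at least $r$ along $D$, and let $k\ge1$. Take a sufficiently ample line bundle $L$ and $r'$ general sections of $\cN\otimes L$. To their images, add general sections of $\cV^\sharp(-kD)\otimes L$. The resulting map $\varphi\colon(L^{-1})^{r'}\to\cV^\sharp$ satisfies (1) and (2), because $\dim D=e-1$ and the added sections are general on $U$. Moreover $d_w(\varphi)\ge\min\{d_w(\psi),kw(D)\}$.

\emph{Approximation.} Let $Z\subset D$ be a closed subset of $X_0$, with radical ideal $I$. Suppose that the completions of $\cV^\sharp$ at the generic points of $Z$ have totally isotropic direct summands of rank $\rho$. Given $M'$, approximate bases of these summands modulo $I^{M'}$ by $\rho$ global sections of an ample twist of $\cV^\sharp$, chosen general on $U$. On a modification they span a subbundle $\cN\subset\cV^\sharp$. The ideal $q(\cN)\OO(-D)$ is contained in $I^{M'}$ outside the preimage of a nowhere dense closed subset $Z'\subset Z$. If $I'$ is the ideal of $Z'$, there is therefore an $M''$ such that
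\begin{equation}\label{eq:approx}
d_w(\cN)\ge M'w(I)-M''w(I')\quad\text{for all }w.
\end{equation}

We now prove the following by induction on $j=1,\dots,e$. For every $k$ there are a map $\varphi$ satisfying (1) and (2), a closed subset of $D$ of codimension greater than $j$ in $X_0$, with ideal $I$, and an integer $M\ge1$ such that
\[
d_w(\varphi)\ge kw(D)-Mw(I)\quad\text{for all }w.
\]
For $j=e$ the subset is empty, and $k=3$ gives the proposition. For $j=1$, apply the two constructions with $Z=D$ and $\rho=r$.

For the inductive step, take $\varphi,I,M$ for the value $k+1$, and put $a=(k+1)M$. Approximate along the zero set of $I$, with $\rho=r+r'$ and $M'=2a$. Since $r\ge e$, the pairing of $\cN$ with $\cM$ has rank $r'$ on all of $U$. On a further modification, $\cN\cap\varphi(\cM)^\perp$ is a subbundle $\cN'$ of rank $r$, and it satisfies \eqref{eq:approx}. We may also assume that $\fa=I^a\OO$, $\fb=\OO(-kD)$ and $\fa+\fb$ are invertible. Consider the sum map
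\[
\psi\colon(\fa\cM\oplus\fb\cN')\otimes(\fa+\fb)^{-1}\longrightarrow\cV^\sharp .
\]
At each point, $\fa+\fb$ equals $\fa$ or $\fb$, so $\psi$ has rank at least $r$. Put $\gamma=w(I)$ and $\delta=w(D)$. The two summands are orthogonal, so $d_w(\psi)$ is the minimum of
\[
d_w(\varphi)+2\max\{0,a\gamma-k\delta\}\quad\text{and}\quad d_w(\cN')+2\max\{0,k\delta-a\gamma\}.
\]
The first number is at least $k\delta$. Indeed, this is clear if $M\gamma\le\delta$, and otherwise $a\gamma-k\delta\ge M\gamma$. The second number is at least $k\delta-M''w(I')$. This is clear if $2a\gamma\le k\delta$, and otherwise it follows from \eqref{eq:approx}. Putting $\psi$ in general position completes the induction.
\end{proof}

\section{A variety of isotropic vectors}\label{s:variety}

We keep the notation of Section~\ref{s:almost}. For a field $\Omega\supset E$, we write $F\Omega$ for the fraction field of $F\otimes_E\Omega$.

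\begin{theorem}\label{th:variety}
Suppose that $n>2^{e+4}$ and that $\cV$ has index at least $(4\cdot2^e+1,\,6\cdot2^e+1)$. Let $E_i$ be finitely many finite extensions of $E$ such that $q$ is isotropic over $FE_i$. Fix finitely many diagrams $E_i\to\Omega\leftarrow E_j$ of algebraic extensions of $E$, with $u(F\Omega)<2n-4$. Then there are a smooth projective rationally connected $E$-variety $Y$ and points $y_i\in Y(E_i)$ such that:
\begin{enumerate}
\item for each of the diagrams, $y_i$ and $y_j$ are $R$-equivalent over $\Omega$;
\item if $Y(E)\ne\emptyset$, then $q$ is isotropic over $F$.
\end{enumerate}
\end{theorem}

The proof occupies this section. Isotropic vectors of bounded degree form an intersection of quadrics, but the given solutions are usually singular points of it. We degenerate $X_0$ to a cone over its boundary. Away from the vertex, $\cM$ then becomes isotropic, and adding a small section of $\cM$ moves a solution into the smooth locus. This plays the part of the teeth of a comb in \cite{KMM}.

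Put $r=9$ if $e=1$ and $r=2^{e+1}+e+2$ if $e\ge2$. Put $r'=r+e-1$. Then
\begin{equation}\label{eq:ranks}
r-6\ge2^e+e,\qquad r-2-2^e\ge2^e+e,\qquad 15\cdot2^{e-1}-r'-1-2^e\ge2^e+e.
\end{equation}
Moreover $r\le4\cdot2^e+1$, and $r+r'\le6\cdot2^e+1$ if $e\ge2$. Since a curve has no points of codimension $2$, the sheaf $\cV$ has index at least $(r,r+r')$ in all cases.

\subsection{Moves}
Let $x,f$ be isotropic vectors with $b(x,f)=1$, and let $y$ be orthogonal to both. Eichler transformations give the path
\[
x(\lambda)=x+\lambda y-\lambda^2q(y)f,\qquad q(x(\lambda))=0,\quad b(x(\lambda),f)=1.
\]
We call it a \emph{move}, with \emph{ends} $x(0)$ and $x(1)$. Its \emph{span} is the subspace $P=\langle x,y,f\rangle$.

\begin{lemma}\label{l:moves}
If $u(F\Omega)<2n-4$, any two nonzero isotropic vectors over $F\Omega$ are joined by a chain of moves.
\end{lemma}

\begin{proof}
Write $\sim$ for the relation of being so joined. Two isotropic vectors that have the same nonzero product with some isotropic vector are the ends of a move. It therefore suffices to prove that $x\sim cx$ for $c\in(F\Omega)^\times$. Choose $f$ as above, and let $q'$ be the restriction of $q$ to $\langle x,f\rangle^\perp$. If $q'(y)\ne0$, then
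\[
x\sim x+y-q(y)f\sim-q(y)f,
\]
where the second step uses the products with $x$. In the same way $cx\sim-c^{-1}q(y')f$ if $q'(y')\neq0$. The form $q'\perp-cq'$ is isotropic, so we can arrange that $q(y')=cq(y)\ne0$.
\end{proof}

Embed all the given fields in $\Ea$, and choose isotropic vectors $x_i\neq0$ over $FE_i$. We fix a finite list of moves containing:
\begin{itemize}
\item a move over $FE_i$ starting at $x_i$, for each $i$;
\item a chain over $F\Omega$ joining the images of $x_i$ and $x_j$, for each diagram;
\item chains over $F\Ea$ joining $x_1$ to every conjugate of every $x_i$.
\end{itemize}
The last chains exist because $u(F\Ea)\le2^e$, by the Tsen--Lang theorem. Let $f_1$ be the vector $f$ of the chosen move at $x_1$. The same bound gives a totally isotropic subspace $N\subset\langle x_1,f_1\rangle^\perp$ over $F\Ea$, of dimension $15\cdot2^{e-1}$.

Choose $D$ so large that, over $U_{\Ea}$, the vectors $x,y,f$ of the listed moves are sections of $\cV$, and the spans $P$, the line $\langle x_1\rangle$ and the space $N$ define subbundles. Apply Proposition~\ref{p:almost} to these subbundles. After a further modification we have the following subbundles on $X_{\Ea}$, where $P$ is a span or $\langle x_1\rangle$:
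\[
\cK_P=\cV\cap P^\perp\subset\cV,\qquad\cM_P=\varphi^{-1}(P^\perp)\subset\cM,\qquad\cN=\cV^\sharp\cap N\cap\varphi(\cM)^\perp\subset\cV^\sharp.
\]
The first two have corank $\dim P$, and $\cN$ has rank $15\cdot2^{e-1}-r'$. The pairing of $\cM_P$ with $\cK_P$ has rank at least $r-2\dim P$ at every point. From now on we omit $\varphi$ from the notation.

\subsection{Degeneration to a cone}
The centres of the modification lie over the ample divisor $D$. Hence $X$ carries a very ample effective divisor $H$ with the same support as $D$. Choose $k$ with $H\le kD$. Let $h_0,\dots,h_\nu$ be a basis of $H^0(X,\OO(H))$, where $h_0$ is the equation of $H$. Put $A=E[\eps]_{(\eps)}$, and let $\cX_1\subset\PP^\nu_A$ be the closure of $X_{E(\eps)}$ embedded by
\[
(T_0:\dots:T_\nu)=(h_0:\eps^kh_1:\dots:\eps^kh_\nu).
\]
The \emph{vertex} is the point $(1:0:\dots:0)$ of the special fibre.

Choose $e$ general pencils of hypersurfaces of degree $e$ in $\PP_E^\nu$. Their base loci avoid the vertex. Any $e$ members, one from each pencil, meet the special fibre in a finite set. Indeed, containing a given variety of positive dimension imposes at least $e+1$ conditions on a hypersurface of degree $e$. The bad $e$-tuples thus have codimension greater than $e$, and a general product of lines avoids them.

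Let $\cX$ be the normalization of the graph of the resulting rational map $\cX_1\dashrightarrow(\PP^1_A)^e$. It is finite over $(\PP^1_A)^e$. Let $\OO(1)$ be the pull-back of $\OO(1,\dots,1)$, which is ample. Let $\Sigma\subset\cX$ be the finite set of points over the vertex, let $\fm$ be its ideal, and put $\cX^\circ=\cX\setminus\Sigma$.

The formula $(\eps^kT_0:T_1:\dots:T_\nu)$ defines a morphism $\cX^\circ\to X$ with two properties:
\begin{itemize}
\item[(a)] some neighbourhood of $\Sigma$, with its special fibre removed, is mapped into $U$;
\item[(b)] local equations of $D$ become divisible by $\eps$.
\end{itemize}
For (a), take the neighbourhood $T_0\ne0$. For (b), note that local equations of $H$ become divisible by $\eps^k$, that $H\le kD$, and that $\cX$ is normal.

We pull bundles back from $X$ to $\cX^\circ$ and extend them to $\cX$ by direct image. The extensions are coherent, since $\Sigma$ has codimension $e+1\ge2$. By (a), there are an integer $c\geq0$ and an ideal sheaf $\cI$, equal to $\OO$ near $\Sigma$, such that $\eps^c\cI x$, $\eps^c\cI y$ and $\eps^c\cI f$ lie in $\cV$ for all the listed moves. Let $\cJ$ be the ideal of the closure of the divisor $2D$ of the generic fibre. It too equals $\OO$ near $\Sigma$.

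For $I\subset\{1,\dots,e\}$, let $t_I=\prod_{i\in I}t_{i1}\prod_{i\notin I}t_{i0}\in H^0(\OO(1))$, where $(t_{i0}:t_{i1})$ are coordinates on the $i$-th line.

\begin{lemma}\label{l:mult}
Let $E\subset\Omega\subset\Ea$. Let $\cA,\cB$ be bundles on $\cX^\circ_\Omega$ with a pairing $\langle\ ,\ \rangle$ into $\OO$ of rank at least $2^e+e$ at every point. Let $\mathcal L$ be $\OO$ or $\cJ$. Then there are integers $a,\ell$ and sections $\alpha_I\in H^0(\cA(a))$ such that:
\begin{enumerate}
\item the $\alpha_I$ define a surjection $\cB\to\OO(a)^{2^e}$ on $\cX_\Omega^\circ$;
\item for all large $m$, the section $\alpha=\sum_It_I^{m-a}\alpha_I$ satisfies
\[
\langle\alpha,H^0(\mathcal L\cB(m))\rangle\supset H^0(\mathcal L\fm^\ell(2m)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both fibres have dimension $e$. So (1) holds for general sections $\alpha_I^0$ of a globally generated twist $\cA(a_0)$. The cokernel of $\cB\to\OO(a_0)^{2^e}$ on $\cX_\Omega$ is then killed by some power $\fm^\ell$.

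Now take $a$ large. After trivializing $\OO(1)$ near $\Sigma$, choose $\alpha_I\equiv\alpha_I^0$ modulo $\fm^{\ell+1}\cA$, and otherwise general. Then (1) holds, and by Nakayama's lemma the cokernel is still killed by the same power $\fm^\ell$. Put $\mathcal F=\mathcal L\fm^\ell$. By Serre vanishing, for large $m$ the image of $H^0(\mathcal L\cB(m))$ contains $H^0(\mathcal F(m+a))^{2^e}$.

Since $\mathcal F$ does not depend on $a$, we may assume that $H^1(\mathcal F(d_1,\dots,d_e))=0$ whenever all $d_i\ge2a$. For each $i$ in turn, apply the Koszul sequence of $t_{i0}^{m-a},t_{i1}^{m-a}$. Its left term has degree $2a$ in the $i$-th variable, so it is exact on global sections. We obtain
\[
\sum_It_I^{m-a}H^0(\mathcal F(m+a))=H^0(\mathcal F(2m)).\qedhere
\]
\end{proof}

We use the lemma finitely many times, and fix $m$ large enough for all these uses. We may assume that $H^0(\cJ\cI(m))\to\OO/\fm^\ell$ is onto for each $\ell$ that occurs. Fix $s\in H^0(\cI(m))$ with no zero on $\Sigma$. Then (2) gives
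\begin{equation}\label{eq:mult}
\langle\alpha,H^0(\mathcal L\cB(m))\rangle+sH^0(\mathcal L\cI(m))=H^0(\mathcal L(2m)).
\end{equation}
By Nakayama's lemma, this is an open condition on $\alpha$ modulo $\eps$.

\subsection{Arcs}
Let $\bM$ be the image of $H^0(\cM(m))$ in $V\otimes_FF(\eps)$, and put
\[
\bV=H^0(\cV(m))+\bM,\qquad\bW=H^0(\OO(2m)),\qquad\bW'=H^0(\cJ(2m)).
\]
These are finite free $A$-modules, and $q$ defines a quadratic map $\bV\to\bW$. We use the same letters after extension of scalars. By Proposition~\ref{p:almost}(3) and property (b),
\begin{equation}\label{eq:qM}
q(\bM)\subset\eps^2\bW\cap\bW'.
\end{equation}
Let $\cY$ be the smooth $E(\eps)$-scheme of vectors $\mathbf x\in\bV$ such that $q(\mathbf x)=0$ and $b(\mathbf x,\cdot)\colon\bV\to\bW$ is onto.

Put $d=2c+1$. Let $R$ be a field $\Omega$ between $E$ and $\Ea$, or the semilocal ring of $\Omega[\lambda]$ at $\lambda=0,1$. Suppose that, over $R[[\eps]]$, we have $\mathbf x_0\in\bV$ and a linear map $\sigma\colon\bW\to\bV$ with
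\begin{equation}\label{eq:newton}
q(\mathbf x_0)\in\eps^{2d+1}\bW,\qquad b(\mathbf x_0,\sigma w)=\eps^dw\quad\text{for all }w.
\end{equation}
For $\mathbf x=\mathbf x_0+\eps^{d+1}\sigma w$, the equation $q(\mathbf x)=0$ reads
\[
w=-\eps^{-2d-1}q(\mathbf x_0)-\eps q(\sigma w).
\]
It has a unique solution, and $\mathbf x\in\cY(R((\eps)))$. If $q(\mathbf x_0)\in\eps^{2d+2}\bW$, then $\mathbf x\equiv\mathbf x_0$ modulo $\eps^{d+2}$.

Let $x$ be an end of a listed move defined over $F\Omega$, and let $f$ be the corresponding vector. Put $\bV_x=\bV\cap x^\perp$. Call $\zeta\in(\bM+\eps\bV)\cap x^\perp$ \emph{admissible} for $x$ if
\begin{equation}\label{eq:adm}
b(\zeta,\bV_x)+sH^0(\cI(m))=\bW.
\end{equation}
For such a $\zeta$, put $\mathbf x_0=\eps^csx+\eps^d\zeta$. Then $q(\mathbf x_0)=\eps^{2d}q(\zeta)\in\eps^{2d+1}\bW$. For $\mathbf v\in\bV_x$ and $g\in H^0(\cI(m))$ we have
\[
b(\mathbf x_0,\mathbf v+\eps^{c+1}gf)\equiv\eps^d\bigl(b(\zeta,\mathbf v)+sg\bigr)\pmod{\eps^{d+1}\bW}.
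\]
So a map $\sigma$ satisfying \eqref{eq:newton} exists. We call the resulting points of $\cY(\Omega((\eps)))$, for all choices of $\zeta$ and $\sigma$, the \emph{arcs attached to $x$}.

Two points of $\cY(\Omega((\eps)))$ are \emph{linked} if they are the values at $\lambda=0,1$ of a point of $\cY(R((\eps)))$, with $R$ the semilocal ring above.

\begin{lemma}\label{l:arcs}
For a listed move over $F\Omega$, there are arcs attached to both ends. Any two of these arcs are joined by a chain of links.
\end{lemma}

\begin{proof}
Let $P$ be the span of the move. By the first inequality of \eqref{eq:ranks}, Lemma~\ref{l:mult} applies to $\cM_P$ and $\cK_P$. It gives $\zeta\in\bM\cap P^\perp$ satisfying \eqref{eq:adm} with $H^0(\cK_P(m))$ in place of $\bV_x$. The construction above then applies over $R$ to $\eps^csx(\lambda)+\eps^d\zeta$. It links an arc attached to $x(0)$ with an arc attached to $x(1)$.

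Now fix an end $x$. If $\zeta$ and $\zeta'$ are admissible, then $(1-\lambda)\zeta+\lambda\zeta'$ satisfies \eqref{eq:adm} over $R[[\eps]]$, by Nakayama's lemma. This links some arc made from $\zeta$ with some arc made from $\zeta'$. Finally, two choices $\sigma,\sigma'$ for the same $\zeta$ are linked by means of $(1-\lambda)\sigma+\lambda\sigma'$.
\end{proof}

\subsection{The component containing the arcs}

\begin{lemma}\label{l:component}
All the arcs lie on one component $\cY_0$ of $\cY$. The scheme $\cY_0\otimes_E\Ea$ is irreducible and stably rational over $\Ea(\eps)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:arcs} and the choice of the list, all the arcs lie on one connected component of $\cY\otimes_E\Ea$. A conjugate of an arc attached to $x_1$ is an arc attached to a conjugate of $x_1$. So this component is stable under the Galois group. It remains to prove that it is stably rational, and we work over $\Ea$.

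Put $x=x_1$ and $f=f_1$, and define submodules of $\bV[1/\eps]$ by
\[
\Lambda_0=H^0(\cJ\cN(m))+\eps^cH^0(\cJ\cI(m))f,\qquad\Lambda_1=H^0(\cM_{\langle x\rangle}(m)).
\]
Here we use that $\cJ\cN\subset\cV$ on the generic fibre. We have
\[
q(\Lambda_0)=0,\qquad b(\Lambda_0,\bV)\subset\bW',\qquad q(\Lambda_1)\subset\bW'.
\]
Over $\Ea(\eps)$, consider the two open conditions
\begin{equation}\label{eq:open}
b(\mathbf x,\Lambda_0)=\bW',\qquad b(\mathbf x,\Lambda_1)+\bW'=\bW.
\end{equation}
Let $Z$ be the set of $\mathbf x$ that satisfy the second condition and $q(\mathbf x)\in\bW'$. Modulo $\bW'$, the map $q$ is affine on the cosets of $\Lambda_1$. So $Z$ is an affine bundle over an open subset of $\bV/\Lambda_1$. It is stable under translation by $\Lambda_0$, so $Z\simeq\Lambda_0\times Z'$. In the same way, the zeros of $q$ that satisfy both conditions form an affine bundle over an open subset of $Z'$. They therefore form an open subset of $\cY$ that is irreducible and stably rational if it is not empty. It suffices to find an arc in this subset.

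Apply Lemma~\ref{l:mult} to $\cM_{\langle x\rangle}$ and $\cK_{\langle x\rangle}$. It gives sections $\alpha_I$ and an admissible vector $\zeta=\sum t_I^{m-a}\alpha_I$. Let $\cA\subset\cK_{\langle x\rangle}$ be the common kernel of the $\alpha_I$. It is a subbundle of corank $1+2^e$ in $\cV$ on $\cX^\circ$, and it does not depend on $m$. By the last two inequalities of \eqref{eq:ranks}, Lemma~\ref{l:mult} applies to $(\cA,\cM_{\langle x\rangle})$ and to $(\cA,\cN)$. Since \eqref{eq:mult} is an open condition, some $\zeta'\in H^0(\cA(m))$ satisfies both
\begin{align}
b(\zeta',H^0(\cJ\cN(m)))+sH^0(\cJ\cI(m))&=\bW',\label{eq:z1}\\
b(\zeta',\Lambda_1)+\bW'&=\bW.\label{eq:z2}
\end{align}
For \eqref{eq:z2}, which is also open, we use Lemma~\ref{l:mult}(2) and the surjectivity of $\bW'\to\OO/\fm^\ell$.

The vector $\zeta+\eps\zeta'$ is admissible. Since $b(\zeta,\zeta')=0$, it follows from \eqref{eq:qM} that $q(\zeta+\eps\zeta')\in\eps^2\bW$. A corresponding arc therefore satisfies
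\[
\mathbf x\equiv\eps^csx+\eps^d\zeta+\eps^{d+1}\zeta'\pmod{\eps^{d+2}\bV}.
\]
For $\mathbf v\in H^0(\cJ\cN(m))$, $g\in H^0(\cJ\cI(m))$ and $\mathbf v_1\in\Lambda_1$, we get
\begin{align*}
b(\mathbf x,\mathbf v)&\in\eps^{d+1}\bigl(b(\zeta',\mathbf v)+\eps\bW'\bigr),\\
b(\mathbf x,\eps^cgf)&\in\eps^{2c}\bigl(sg+\eps\bW'\bigr),\\
b(\mathbf x,\mathbf v_1)&\in\eps^{d+1}\bigl(b(\zeta',\mathbf v_1)+\eps\bW\bigr)+\bW'.
\end{align*}
By \eqref{eq:z1}, \eqref{eq:z2} and Nakayama's lemma, $\mathbf x$ satisfies \eqref{eq:open} after inverting $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:variety}]
Spread $\cY_0$ out over an open subset of the $\eps$-line, and let $Y$ be a smooth projective compactification of the total space. By Lemma~\ref{l:component}, $Y_{\Ea}$ is stably rational, so $Y$ is rationally connected. Let $y_i\in Y(E_i)$ be the limit at $\eps=0$ of an arc attached to $x_i$.

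For (1), by Lemma~\ref{l:arcs} it suffices to show that linked points have $R$-equivalent limits. A link is a rational map from the regular surface $\Spec R[[\eps]]$ to $Y$, defined where $\eps\neq0$. Its restriction to $\eps=0$ extends to a map $g\colon\PP^1_\Omega\to Y$. Resolve the rational map at $\lambda=\eps=0$ by blowing up points. The strict transforms of the two axes are then joined by a chain of curves $\PP^1_\Omega$ meeting at rational points. Hence the limit along $\lambda=0$ is $R$-equivalent to $g(0)$. The same argument applies at $\lambda=1$.

For (2), note that $q$ is isotropic over $F\,E(Y)$. So, for some finite-dimensional $E$-subspace $V'\subset V$, the closed subscheme of $\PP(V')$ defined by $q=0$ has an $E(Y)$-point. If $Y(E)\neq\emptyset$, it has an $E$-point by the Lang--Nishimura lemma.
\end{proof}

\section{The $u$-invariant of function fields}\label{s:main}

We return to the complete field $K$. A \emph{place} of a finitely generated extension of $K$ is a rank one valuation that extends $v$ or is trivial on $K$.

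\subsection{Choice of a curve}
The forms we consider may have Witt index $1$ at some divisors. The next lemma places all such divisors in the fibres of a map to a curve.

\begin{lemma}\label{l:curve}
Let $t\ge2$ and $\mu\ge2^{t+3}$, and suppose that $u_j(K)\le\mu/2^{t-j}$ for all $j<t$. Let $F/K$ be finitely generated of transcendence degree $t$. Let $q$ be a nonsingular form over $F$ of dimension $n>\mu/2+2^{t+2}$. Then $F$ is a regular extension of a function field $E$ in one variable over $K$, and there are $X_0$ and $\cV$ as in Section~\ref{s:almost} with index at least $(4\cdot2^e+1,\,6\cdot2^e+1)$, where $e=t-1$.
\end{lemma}

\begin{proof}
Write $q=\langle a_1,\dots,a_n\rangle$. Choose a smooth projective model $X_1$ of $F/K$ and a simple normal crossings divisor $\Delta\ne0$ containing the zeros and poles of the $a_i$. Write $\operatorname{div}a_i=2D_i+\Delta_i$ with $0\le\Delta_i\le\Delta$, and put $\cV=\bigoplus\OO(D_i)$.

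Let $\xi\in X_1$ lie on exactly $j$ components of $\Delta$. Near $\xi$, the lattice $\cV^\sharp$ is an orthogonal sum of at most $2^j$ blocks. Each block is a unimodular form multiplied by a monomial in the local equations of $\Delta$. Let $a(\xi)$ be the sum of the dimensions of the anisotropic parts of the residues of these unimodular forms. By Hensel's lemma, $\cV^\sharp\otimes\widehat\OO_\xi$ has a totally isotropic direct summand of rank $(n-a(\xi))/2$.

On a stratum $S$ of $\Delta$ of codimension $j$, the blocks give forms over $K(S)$, defined up to scalars. By the Tsen--Lang theorem, there is a finite Galois extension $K'/K$ such that all these forms have anisotropic part of dimension at most $2^{t-j}$ on every component of $S_{K'}$. Let $L$ be sufficiently ample and let $h'$ be a general section of $L$ over $K'$. The divisors of any two distinct conjugates of $h'$ meet each stratum in codimension $2$. Let $h$ be the norm of $h'$, and let $\delta\neq0$ be a section of the same line bundle as $h$ that vanishes on $\Delta$. Put $z=\delta/h$. Let $E$ be the algebraic closure of $K(z)$ in $F$, and let $X_0$ be a normal projective model of $F/E$ that maps to $X_1$.

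Let $\xi'\in X_0$ have codimension $i\ge1$, and let $\xi$ be its image in $X_1$. If $\xi\notin\Delta$, then $\cV$ is unimodular at $\xi'$. Its residue form has anisotropic part of dimension at most $u_{t-i}(K)\le\mu/2^i$.

Suppose that $\xi$ lies on exactly $j\ge1$ components of $\Delta$. Since $z$ is a unit at $\xi'$, we have $h(\xi)=0$. Choose $\xi_1$ above $\xi$ in $(X_1)_{K'}$ with $h'(\xi_1)=0$. If $\xi_1$ and $\xi$ have the same residue field, specialization on the smooth stratum gives $a(\xi)\le2^j2^{t-j}\le\mu/4$. Otherwise $\xi_1$ is fixed by a nontrivial element of the Galois group, so it lies on two conjugate divisors. Its residue field then has transcendence degree at most $t-j-2$, and $a(\xi)\le2^j\mu/2^{j+2}=\mu/4$.

We thus obtain totally isotropic direct summands of rank at least $(n-\mu/2)/2>4\cdot2^e$ in codimension $1$. In higher codimension the rank is at least $(n-\mu/4)/2>6\cdot2^e$.
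\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{th:lg}
Suppose that $\Gamma_K$ is countable. Let $F/K$ be finitely generated of transcendence degree $t\ge1$, and let $q$ be a form over $F$ of dimension $n>\frac12\mu_t(K)+2^{t+2}$. If $q$ is isotropic over the completion of $F$ at every place, then $q$ is isotropic.
\end{theorem}

\begin{theorem}\label{th:main}
For every $K$ and every $t\ge0$, we have $u_t(K)\le\mu_t(K)$.
\end{theorem}

\begin{proof}[Proof of both theorems]
We first treat all fields with countable value group, by a common induction on $t$. We may assume that $\mu=\mu_t(K)$ is finite. Theorem~\ref{th:main} for $t=0$ follows from Proposition~\ref{p:beta}. Theorem~\ref{th:lg} for $t=1$ holds for all $n\ge3$, by Mehmeti's local--global principle \cite[Corollary 3.19]{Me}. Assume now that both theorems hold below $t$.

\emph{Step 1: Theorem~\ref{th:lg} for $t\ge2$.} We may assume that $q$ is nonsingular. Choose $E$, $X_0$ and $\cV$ by Lemma~\ref{l:curve}. Let $E_w$ be the completion of $E$ at a place $w$. Then
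\[
\mu_{t-1}(E_w)\le\mu.
\]
If $w$ extends $v$, this follows from Proposition~\ref{p:beta}. Otherwise $E_w=K'((\pi))$ with $K'/K$ finite, and $\beta_{t-1}(E_w)=2u_{t-1}(K')\le\mu$ by induction. In particular $u(FE_w)\le\mu$ and $u_{t-2}(E_w)\le\mu/2$.

Consider a place of $FE_w$ over $E_w$. If it is nontrivial on $F$, it restricts to a place of $F$, so $q$ is isotropic over the completion. If it is trivial on $F$, it is also trivial on $E_w$. Then $q$ has unit coefficients, and the residue field has $u$-invariant at most $u_{t-2}(E_w)<n$. Again $q$ is isotropic over the completion. By induction, $q$ is isotropic over $FE_w$.

An isotropic vector is a point of an $E$-variety, as at the end of Section~\ref{s:variety}. A Henselian field of rank one and characteristic $0$ is existentially closed in its completion \cite{MB}. So $q$ is isotropic over $FE'$, for a finite extension $E'/E$ contained in the Henselization at $w$. The places of $E$ correspond to the points of the analytic curve $C$, and $E'$ embeds in the field of meromorphic functions on a neighbourhood of $w$. We obtain a nice cover $(U_i)$ and finite extensions $E_i\subset\mathfrak M(W_i)$ as in Proposition~\ref{p:patch}, with $q$ isotropic over each $FE_i$. At each overlap $\eta$, existential closedness also gives
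\[
u(F\Omega_\eta)\le u(F\mathcal H(\eta))\le\mu<2n-4.
\]
Finally $n>2^{t+3}=2^{e+4}$. Apply Theorem~\ref{th:variety} to the diagrams $E_i\to\Omega_\eta\leftarrow E_j$. By Proposition~\ref{p:patch}, the resulting variety $Y$ has an $E$-point. Hence $q$ is isotropic.

\emph{Step 2: Theorem~\ref{th:main} for $t\geq1$.} If $n>\mu$, then $n>\mu/2+2^{t+2}$. So it suffices to show that $u(F_w)\le\mu$ at every place $w$ of $F$. If $w$ extends $v$, this is Proposition~\ref{p:beta}. Suppose that $w$ is trivial on $K$ and has rational rank $\rho\ge1$. Its residue field has transcendence degree at most $t-\rho$ over $K$. Springer's theorem and the induction hypothesis give $u(F_w)\le2^\rho u_{t-\rho}(K)\le\mu$.

\emph{Step 3: uncountable value groups.} Given $F$ and $q$, choose a countable elementary valued subfield $K_0\subset K$ over which they are defined. It suffices to show that $\beta_t(\widehat K_0)\le\beta_t(K)$. In the non-dyadic case the index $|\Gamma/2\Gamma|$, which we may assume finite, is unchanged. Also $u_t(\Kb_0)\le u_t(\Kb)$, because $\Kb_0$ is existentially closed in $\Kb$. In the dyadic case the value groups are dense. Every norm is then arbitrarily close to the maximum norm in some basis, so an upper bound for $\iota(K)$ is expressed by first-order sentences. It passes to $K_0$, and by approximation to $\widehat K_0$.
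\end{proof}

\subsection{Relation with Springer's theorem}

\begin{corollary}\label{cor:main}
Let $t\ge0$.
\begin{enumerate}
\item If $\charact\Kb\ne2$, then $\beta_t(K)\le u_t(K)\le\max\{\beta_t(K),2^{t+3}\}$. In particular, $u_t(K)$ is finite if and only if $\Gamma_K/2\Gamma_K$ and $u_t(\Kb)$ are finite, and \eqref{eq:nondyadic} holds when $\beta_t(K)\ge2^{t+3}$.
\item If $v$ is discrete and $\Kb$ is imperfect of characteristic $2$, then $u_t(K)\le2^{t+2}[\Kb:\Kb^2]$. For every $t$ and every finite value of $[\Kb:\Kb^2]$, the bound is attained by some $K$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $k/\Kb$ be finitely generated of transcendence degree $t$. Start from a Gauss valuation and lift minimal polynomials. This gives a finitely generated extension $F/K$ of transcendence degree $t$, with a valuation whose value group is $\Gamma_K$ and whose residue field is $k$. Springer's theorem gives $u(F)\ge|\Gamma_K/2\Gamma_K|\,u(k)$. The upper bound is Theorem~\ref{th:main}.

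(2) By Lemma~\ref{l:iota}(1), $\beta_t(K)\le2^{t+2}[\Kb:\Kb^2]$. The right side is at least $2^{t+3}$, so Theorem~\ref{th:main} gives the bound. It is attained in Example~\ref{ex:sharp}.
\end{proof}

\end{document}
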